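\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}\newcommand{\HH}{\mathbb H}\newcommand{\kk}{\mathbf k}
\newcommand{\E}{\mathcal E}\newcommand{\Ex}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}\newcommand{\eps}{\varepsilon}
\newcommand{\ent}{\mathrm H}\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\tr}{tr}

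\title{Spectral independence and the super-approximation conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine exactly when a compact real or $p$-adic analytic group is spectrally independent from an arbitrary compact group. Whenever it is, the spectral gap of a random walk on the product is comparable to the smaller of the gaps of its marginals. For walks generated by rational matrices we treat all places at once, and prove the super-approximation conjecture for all perfect groups and all moduli.

One ingredient is an entropy argument which turns the absence of a spectral gap into an approximate subgroup carrying an almost invariant measure.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a compact group, always assumed metrizable, and let $\mu$ be a symmetric Borel probability measure on $G$. Write $\mu^{(\ell)}$ for the law of the associated random walk after $\ell$ steps, and $\lambda(\mu)$ for the norm of $f\mapsto\mu*f$ on the functions of mean zero in $L^2(G)$. The measure has a \emph{spectral gap} if $\lambda(\mu)<1$.

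A measure on $G_1\times G_2$ with a spectral gap passes it on to both marginals. Golsefidy, Mallahi-Karai and Mohammadi \cite{GMM} call $G_1$ and $G_2$ \emph{spectrally independent} if the converse holds for all symmetric measures. Their main theorem establishes this property for compact open subgroups of almost simple real or $p$-adic groups which are not locally isomorphic. Our first result replaces their hypotheses by a necessary and sufficient condition, and allows one of the two groups to be arbitrary.

\begin{thmA}\label{A}
Let $G_1$ be a compact real or $p$-adic analytic group, and let $G_2$ be any compact group. Then $G_1$ and $G_2$ are spectrally independent if and only if they have no common nontrivial quotient and at least one of their abelianizations has finite exponent.
\end{thmA}

The main application in \cite{GMM} is a uniform spectral gap, at any two places, for Zariski dense subgroups of an absolutely almost simple $\Q$-group. This gives expansion modulo integers with at most two prime factors. Our second result removes the restrictions on the group and on the number of places.

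\begin{thmA}[Super-approximation]\label{B}
Let $\Omega\subseteq\GL_n(\Z[1/q_0])$ be a finite symmetric set generating an infinite group $\Gamma$. The Cayley graphs of $\Gamma\bmod q$ with respect to $\Omega$, where $q$ runs over all positive integers prime to $q_0$, form a family of expanders if and only if the identity component of the Zariski closure of $\Gamma$ is perfect.
\end{thmA}

Both theorems are sharpened in the next section. The first comes with a linear bound for the gap, and the second extends to the Archimedean place.

\section{Statement of results}

An \emph{analytic group} is a real or $p$-adic Lie group, not necessarily connected. Quotients, commutator subgroups and abelianizations are understood topologically. The marginals of a measure $\mu$ on $G_1\times G_2$ are denoted by $\mu_1$ and $\mu_2$.

\begin{theorem}\label{main}
For a compact analytic group $G_1$ and a compact group $G_2$, the following are equivalent.
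\begin{enumerate}
\item $G_1$ and $G_2$ are spectrally independent.
\item They have no common nontrivial quotient, and $G_1^{\rm ab}$ or $G_2^{\rm ab}$ has finite exponent $e$.
\item There is $c>0$ such that every symmetric probability measure $\mu$ on $G_1\times G_2$ satisfies
\[
1-\lambda(\mu)\ \ge\ c\,\min\{1-\lambda(\mu_1),\,1-\lambda(\mu_2)\}.
\]
\end{enumerate}
Moreover, $c$ can be chosen to depend only on $G_1$ and $e$.
\end{theorem}

The bound is optimal up to the value of $c$, since $\lambda(\mu)\ge\lambda(\mu_i)$. If $G_1$ has a perfect Lie algebra, then $G_1^{\rm ab}$ is finite, and so $c$ does not depend on $G_2$. The next theorem allows common quotients. It applies for instance when $G_1=G_2$, and by induction to any finite number of factors.

\begin{theorem}\label{dense}
Let $G_1$ be a compact analytic group with finite abelianization, and let $G_2$ be a compact group. Let $\mu$ be a symmetric probability measure such that the support of $\mu^{(2)}$ generates a dense subgroup of $G_1\times G_2$. If $\mu_1$ and $\mu_2$ have a spectral gap, then so does $\mu$.
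\end{theorem}

The main theorem of \cite{GMM} has to be read with a proviso about finite quotients: the first congruence subgroups of $\SL_2(\Z_p)$ and $\SL_3(\Z_p)$ both map onto $\Z/p\Z$. One may either exclude common quotients or assume that the walk generates the product. Theorems~\ref{main} and~\ref{dense} contain these two versions.

\begin{theorem}\label{global}
Let $\Omega\subseteq\GL_n(\Q)$ be a finite symmetric set containing $1$, and suppose that the Zariski closure of $\Gamma=\gen\Omega$ has perfect identity component. Let $V_\Gamma$ be the set of places of $\Q$, finite or infinite, at which $\Gamma$ is bounded. Then the uniform measure on $\Omega$ has a spectral gap on the closure of $\Gamma$ in $\prod_{\nu\in V_\Gamma}\GL_n(\Q_\nu)$.
\end{theorem}

This gives the sufficiency in Theorem~\ref{B}. The necessity is known \cite{GV}, \cite[\S2.2]{G2}.

The study of expansion for such groups goes back to Bourgain and Gamburd \cite{BG}. Golsefidy and Varj\'u \cite{GV} treated square-free moduli and asked about general ones. Golsefidy \cite{G2} extended their theorem to moduli with bounded exponents, and this is the one expansion result that we use for Theorem~\ref{B}. For unrestricted moduli, the conjecture was known for Zariski dense subgroups of $\SL_n(\Z)$ by Bourgain and Varj\'u \cite{BV}, for integral groups with $\Q$-simple closure by He and de Saxc\'e \cite{HdS}, and for $\SL_2\times\SL_2$ and the special affine group of the plane by Tang and Zhang \cite{TZ}. Prime power moduli are the subject of \cite{G1,G2}. An issue in that argument for groups with several simple factors is raised in \cite[\S2]{TZ}. We do not use the prime power case, and obtain a new proof of it.

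The core of Theorem~\ref{global} is a criterion which applies to arbitrary measures. Let $\HH\subseteq\GL_n$ be a nontrivial connected perfect group over a number field $\kk$. For each $p$ in a set $\mathcal P$ of primes fix \emph{one} place above $p$, with completion $\kk_p$ and ring of integers $\OO_p$. Let $G_p$ be an open subgroup of $\HH(\kk_p)\cap\GL_n(\OO_p)$, equal to it for almost all $p$. Adapting a term from \cite{GMM}, we call $G=\prod_{p\in\mathcal P}G_p$ a \emph{coherent product}. We call it \emph{simple} if $\HH$ is simply connected and absolutely almost simple. Moduli are always composed of primes from $\mathcal P$.

\begin{theorem}\label{criterion}
A symmetric probability measure $\mu$ on a simple coherent product $G$ has a spectral gap if and only if both of the following hold.
\begin{enumerate}
\item For every $K$, the image of $\mu$ on $\prod_p(G_p\bmod p^K)$ has a spectral gap.
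\item There are $c,C>0$ such that for every modulus $q$ and some $0\le\ell\le C\log q$,
\[
\mu^{(2\ell)}\{g: g\equiv1\bmod q\}\le Cq^{-c}.
\]
\end{enumerate}
\end{theorem}

For arithmetic walks, (2) follows from Kesten's theorem. We do not know whether it can be omitted in general. For a single prime, that is the $p$-adic form of the spectral gap conjecture.

\subsection{Outline of the arguments}
The proofs of Theorems~\ref{main} and~\ref{dense} use neither approximate groups nor approximate homomorphisms. An almost invariant vector in a representation of $G_1\times G_2$ is an almost intertwining operator, and a gap on $G_1$ makes it nearly a co-isometry. This step is familiar from quantum expanders, see e.g.\ \cite{P}. We use the operator to move a bounded test matrix from one side to the other. This reduces the problem to finitely many representations of $G_1$, together with its characters.

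Theorem~\ref{criterion} is proved by contradiction, in three steps.

{\bf Step 1.} The multiplicity argument of Sarnak and Xue \cite{SX}, combined with an argument of Arora, Barak and Steurer \cite{ABS}, gives an almost invariant measure of small support modulo some $q$. By minimizing entropy we find an approximate subgroup $A$ of small density which \emph{carries} an almost invariant measure. The minimization is in the spirit of Hamidoune's atoms \cite{Ham} and of \cite{GGMT}, and uses the entropy calculus of \cite{T}. The usual flattening argument of \cite{BG} gives $A$ mass $q^{-\delta}$ only. Having full mass lets us use the gap of every quotient, however small that quotient is compared to $q$.

{\bf Step 2.} Boundedly many sums and products of elements of $\Ad(A)$ cover a large ideal of a matrix ring modulo $q$. We prove this first for prime powers. Step 3 then gives a uniform gap for the factors $G_p$, and we feed this back to treat general $q$. The tools are a form of the leftover hash lemma \cite{ILL} and two ideas from Bourgain's work \cite{Bou} on $\Z/q\Z$: adding sets of valuations, and gluing coprime moduli by testing whether a section is additive. A nonabelian form of the second idea is central to \cite{TZ}.

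{\bf Step 3.} We let this ideal act on the congruence layers of $G$, and find that a bounded power of $A$ is too large.

For Theorem~\ref{global}, we cut the closure of a group with semisimple Zariski closure into finitely many simple coherent products, and join them by the method of Theorem~\ref{main}. The unipotent radical is handled by passing to absolute values of functions, as Lindenstrauss and Varj\'u \cite{LV} do for affine groups.

\section{Preliminaries and notation}

\subsection{Energy}
Fix a symmetric probability measure $\mu$ on $G$. For a vector $v$ in a unitary representation $\pi$, put
\[
\E(v)=\tfrac12\int\|\pi(g)v-v\|^2\,d\mu(g)=\langle v-\pi(\mu)v,v\rangle,\qquad \gamma(\pi)=\inf_{\|v\|=1}\E(v).
\]
For a quotient $Q$ of $G$, let $\gamma(Q)$ be the infimum of $\gamma(\pi)$ over the nontrivial irreducible representations of $Q$, with $\gamma(Q)=1$ if $Q$ is trivial. Computed for $\mu^{(2)}$, the number $\gamma(G)$ equals $1-\lambda(\mu)^2$. If $\mu$ has an atom at $1$, then $\lambda(\mu)<1$ is equivalent to $\gamma(G)>0$. So we may work with $\gamma$ throughout.

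An equivariant $L$-Lipschitz map multiplies energy by at most $L^2$. If $\pi$ factors through $Q$ and $v^Q$ is the invariant part of $v$, then
\begin{equation}\label{poincare}
\gamma(Q)\,\|v-v^Q\|^2\le\E(v).
\end{equation}
For a unit vector $f\ge0$ in $L^2(Q)$ with mean $a$, we have $\|f-1\|_2^2=2(1-a)\le2(1-a^2)$. Hence
\begin{equation}\label{positive}
\gamma(Q)\,\|f-1\|_2^2\le2\E(f).
\end{equation}
Norms of matrices are Hilbert--Schmidt norms unless marked otherwise.

\subsection{Almost invariant measures}
We write $\ent$ for Shannon entropy, and measure distances between laws in the total variation norm. For a probability measure $\nu$ on a quotient of $G$, or a random variable with law $\nu$, put
\[
\partial(\nu)=\int\|g\nu-\nu\|\,d\mu(g).
\]
This is convex in $\nu$, and it does not increase under convolution on the right or projection to a quotient. If $\nu$ has density $f^2$ with $f\ge0$, then
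\begin{equation}\label{cheeger}
2\E(f)\le\partial(\nu)\le2\sqrt{2\E(f)}.
\end{equation}
With \eqref{positive}, this shows that the image of such a $\nu$ in a quotient $Q$ satisfies
\begin{equation}\label{equi}
\|\nu_Q-{\rm Haar}_Q\|\le2\sqrt{\partial(\nu)/\gamma(Q)}.
\end{equation}

\subsection{Coherent products}
Let $G$ be a coherent product and $\mathfrak h={\rm Lie}(\HH)$. Outside a finite set of primes, which includes $2$, $3$ and the ramified ones, put $L_p=\mathfrak h(\kk_p)\cap M_n(\OO_p)$. At the remaining primes, let $L_p$ be this lattice multiplied by a large power of $p$. Put
\[
G_p(0)=G_p,\qquad G_p(m)=\exp(p^mL_p)\quad(m\ge1),\qquad R_p=\End_{\OO_p}(L_p),
\]
and let $G(q)=\prod_pG_p(v_p(q))$ and $G[K]=\prod_pG_p(K)$. The following standard facts hold with an integer $D$ independent of $p$.
\begin{enumerate}
\item[(L1)] For $m\ge1$, $G_p(m)$ is a normal pro-$p$ subgroup of index at most $p^{Dm}$. It lies between the kernels of reduction modulo $p^{m+D}$ and $p^m$, and it equals the latter for almost all $p$. If $g\in G_p(i)$, $h\in G_p(j)$ and $1\le i\le j$, then
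\[
\log gh\equiv\log g+\log h\bmod p^{i+j}L_p,\qquad \log[g,h]\equiv[\log g,\log h]\bmod p^{2i+j}L_p.
\]
\item[(L2)] $R_p$ has $\Z_p$-rank at most $D$, and $p^DL_p\subseteq[L_p,L_p]$.
\item[(L3)] If $G$ is simple, $G_p(m)$ has index at most $p^D$ in the kernel of $\Ad\bmod p^m$.
\item[(L4)] If $G$ is simple, the additive span of $\Ad(G_p)\ad(L_p)$ contains $p^DR_p$.
\end{enumerate}
Here (L1) comes from the Campbell--Hausdorff formula, see \cite{DDMS}. The other three are the integral forms of statements over $\kk$: $\mathfrak h$ is perfect, $\ad$ is injective, and $\Ad(\HH)\ad(\mathfrak h)$ spans $\End(\mathfrak h)$ by Burnside's theorem. Each holds over $\OO_p$ for almost all $p$, and up to a power of $p$ at the remaining primes.

Let $m'\ge m>D$. By (L1) and (L2), the group $[G_p(m),G_p(m')]$ covers $G_p(m+m'+D)$ modulo $G_p(m+m'+D+1)$. Letting $m'$ vary, we obtain
\begin{equation}\label{comm}
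[G_p(m),G_p(m)]\supseteq G_p(2m+D)\qquad(m>D).
\end{equation}

The \emph{conductor} of an irreducible representation is the least $q$ such that it is trivial on $G(q)$. The next lemma is a case of \cite[Proposition 19]{G2}; we include a proof for our filtration.

\begin{lemma}\label{quasi}
If $G$ is simple, there is $\alpha>0$ such that $\dim\pi\ge q^\alpha$ for every irreducible $\pi$ of sufficiently large conductor $q$.
\end{lemma}
\begin{proof}
Consider a local factor of $\pi$ of dimension $d$ and conductor $p^l>1$, and let $j=\lfloor\log_pd\rfloor$. The pro-$p$ group $G_p(1)$ acts by monomial matrices in some basis. Its $p^j$-th powers, which form $G_p(j+1)$, therefore act diagonally. By \eqref{comm}, $p^l\le d^2p^{3D+2}$.

For almost all $p$, the group $G_p$ is perfect and $G_p/G_p(1)$ is quasi-simple of Lie type in characteristic $p$. Then no nontrivial finite quotient of $G_p$ has a normal Sylow $p$-subgroup. A finite linear group of degree less than $(p-1)/2$ has one \cite{FT}, so $p\le2d+1$ and $p^l\le d^{O(1)}$. Multiply over $p$.
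\end{proof}

\begin{lemma}\label{smooth}
Let $G$ be simple, and let $g_1,\dots,g_s$ be independent Haar random elements of $G_p$. The law of $\sum_i\Ad g_i$ is within $2D^2/s$ of a law invariant under translation by $p^{2D+1}R_p$.
\end{lemma}
\begin{proof}
Let $M$ be the span in (L4). There are $h_1,\dots,h_D\in G_p$ such that the sets $\Ad(h_i)\ad L_p$ span $M/pM$, and the same is then true of $gh_1,\dots,gh_D$ for every $g$. So $\Ad(g)\ad L_p$ escapes a given proper subspace of $M/pM$ with probability at least $1/D$. By Markov's inequality and Nakayama's lemma, the map $\Lambda(X)=\sum_i\Ad(g_i)\ad X_i$ from $L_p^s$ to $M$ is onto with probability at least $1-D^2/s$.

Fix such $g_i$, and choose a $\Z_p$-linear $\Theta:R_p\to L_p^s$ with $\Lambda\Theta=p^D$. For $m=D+1$, the exponential series gives
\[
\sum_i\Ad\big(g_i\exp(p^mX_i)\big)=\sum_i\Ad g_i+p^m\Lambda\big(X+p\Theta\Psi(X)\big),
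\]
where $\Psi:L_p^s\to R_p$ preserves congruences modulo powers of $p$. The map $X\mapsto X+p\Theta\Psi(X)$ is bijective modulo every power of $p$, so it preserves Haar measure. For Haar random $X$, the displayed sum is thus uniform on a coset of $p^mM$. Finally, replacing $g_i$ by $g_i\exp(p^mX_i)$ does not change the law of $(g_1,\dots,g_s)$.
\end{proof}

\subsection{Two known spectral gaps}
\begin{theorem}[{\cite[Theorem 1]{G2}, bounded exponents}]\label{bounded}
Let $\Omega\subseteq\GL_n(\Z[1/q_0])$ be finite and symmetric, and suppose that the Zariski closure of $\gen\Omega$ has perfect identity component. For every $K$, the Cayley graphs of $\gen\Omega\bmod q$ are expanders as $q$ ranges over the integers prime to $q_0$ with $v_p(q)\le K$ for all $p$.
\end{theorem}

\begin{theorem}[\cite{BdS}]\label{real}
Let $\mu$ be a finitely supported symmetric probability measure on a connected compact simple Lie group. Suppose that its support generates a dense subgroup and acts on the Lie algebra by matrices with algebraic entries in some basis. Then $\mu$ has a spectral gap.
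\end{theorem}

Theorem~\ref{real} is needed only for the Archimedean place in Theorem~\ref{global}.

\section{Almost invariant operators}\label{s:op}

In this section $G=G_1\times G_2$ for arbitrary compact groups with $\gamma(G_1)>0$. Let $\pi$ and $\rho$ be irreducible representations of $G_1$ and $G_2$, and let $d=\dim\pi$. We realize $\pi\otimes\bar\rho$ on operators $T:V_\rho\to V_\pi$ by $gT=\pi(g_1)T\rho(g_2)^{-1}$.

\begin{lemma}\label{polar}
If $\|T\|^2=d$, then $\|(TT^*)^{1/2}-I\|^2\le4\E(T)/\gamma(G_1)$.
\end{lemma}
\begin{proof}
The map $T\mapsto P=(TT^*)^{1/2}$ is equivariant, and it is $\sqrt2$-Lipschitz by the Araki--Yamagami inequality \cite{AY}. The invariant part of $P$ is $aI$ with $0\le a\le1$. By \eqref{poincare}, $\|P-I\|^2=2d(1-a)\le2\|P-aI\|^2\le4\E(T)/\gamma(G_1)$.
\end{proof}

Let $\Sigma$ be a set of nontrivial irreducible representations of $G_1$. A \emph{$(\Sigma,\beta)$-test} for $\pi$ is a matrix $b\in\End(V_\pi)$ with $\|b\|_{\rm op}\le1$ and $\|b\|\ge\beta\sqrt d$, whose conjugates $b_x=\pi(x)b\pi(x)^{-1}$ span a representation with all constituents in $\Sigma$.

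\begin{proposition}\label{test}
Let $\gamma_\Sigma$ be the infimum of $\gamma(\sigma\otimes\tau)$ over $\sigma\in\Sigma$ and irreducible representations $\tau$ of $G_2$. If $\pi$ has a $(\Sigma,\beta)$-test, then
\[
\gamma(\pi\otimes\bar\rho)\ge\frac{\beta^2}{64}\min\{\gamma(G_1),\gamma_\Sigma\}.
\]
\end{proposition}
\begin{proof}
Let $\|T\|^2=d$ and $\E(T)=\eps d$. We may assume that $\eps\le\beta^2\gamma(G_1)/64$. Write $T=PU$ in polar form, and put $P_1=\min(P,1)$ and $S=P_1U$. Then $S$ is the point nearest to $T$ in the unit ball of the operator norm. This ball is convex and invariant, so $\E(S)\le\eps d$. Lemma~\ref{polar} gives $\|P_1-I\|\le\|P-I\|\le\beta\sqrt d/4$.

Define $F\in L^2(G_1;\End V_\rho)$ by $F(x)=S^*b_xS$. For every $x$,
\[
\|F(x)\|=\|P_1b_xP_1\|\ge\|b\|-2\|P_1-I\|\ge\beta\sqrt d/2.
\]
Let $G$ act by $(gF)(x)=\rho(g_2)F(g_1^{-1}x)\rho(g_2)^{-1}$. This equals $(gS)^*b_x(gS)$, so $\E(F)\le4\E(S)\le4\eps d$. On the other hand, $F$ lies in a sum of representations $\bar\sigma\otimes\tau$ with $\sigma\in\Sigma$, and $\gamma$ is unchanged by complex conjugation. Hence $\E(F)\ge\gamma_\Sigma\beta^2d/4$.
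\end{proof}

\begin{lemma}\label{clifford}
Let $N$ and $P$ be closed normal subgroups of $G_1$.
\begin{enumerate}
\item If $\pi|_N$ is reducible, then $\pi$ has a $(\Sigma,1)$-test, where $\Sigma$ consists of the nontrivial irreducible representations of $G_1/N$.
\item If $P$ is pronilpotent and $d>1$, then $\pi$ is reducible on the Frattini subgroup $\Phi(P)$, and hence on $[P,P]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Clifford's theorem, $\pi|_N$ is an orthogonal sum of $s\ge2$ irreducible pieces of equal dimension. Let $b$ act on them by the $s$ distinct $s$-th roots of unity. It is unitary, has trace zero, and commutes with $\pi(N)$.

(2) We may assume that $\pi|_P$ is irreducible. Finite nilpotent groups are monomial, so $\pi|_P$ is induced from a maximal open subgroup. It is reducible on that subgroup, which contains $\Phi(P)$.
\end{proof}

Characters of $G_1$ are trivial on $[P,P]$, so we obtain the following.

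\begin{corollary}\label{join}
If $P$ is a closed normal pronilpotent subgroup of $G_1$, then
\[
\gamma(G_1\times G_2)\ge\tfrac1{64}\min\big\{\gamma(G_1),\ \gamma(G_1/[P,P]\times G_2)\big\}.
\]
\end{corollary}

\section{Proof of Theorems~\ref{main} and~\ref{dense}}

Let $G_1$ be analytic, and suppose that $\gamma_0=\min\{\gamma(G_1),\gamma(G_2)\}>0$. The zero Lie algebra counts as semisimple.

\begin{lemma}\label{finite}
There are a finite set $\Sigma$ and $\beta>0$, depending only on $G_1$, such that every irreducible representation of $G_1$ of dimension greater than one has a $(\Sigma,\beta)$-test. For $\sigma\in\Sigma$, the Lie algebra of $\sigma(G_1)$ is semisimple.
\end{lemma}
\begin{proof}
A compact $p$-adic analytic group has an open normal finitely generated pro-$p$ subgroup $P$. Then $\Phi(P)$ is open, and Lemma~\ref{clifford} applies.

In the real case, let $X_1,\dots,X_m$ be a basis of $\mathfrak s=[{\rm Lie}\,G_1,{\rm Lie}\,G_1]$ which is orthonormal for a $G_1$-invariant inner product. If $d\pi(\mathfrak s)=0$, then $\pi(G_1^\circ)$ is abelian, and Lemma~\ref{clifford}(1) applies with $N=G_1^\circ$. Otherwise $\sum_id\pi(X_i)^*d\pi(X_i)=aI$ with $a>0$, by Schur's lemma. The matrices $b_i=d\pi(X_i)/\sqrt a$ satisfy $\|b_i\|_{\rm op}\le1$ and $\sum\|b_i\|^2=\dim\pi$. So one of them is a test with $\beta=m^{-1/2}$, provided that $\Sigma$ contains the constituents of $\mathfrak s\otimes\mathbb C$.
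\end{proof}

\begin{lemma}\label{isolated}
Let $K\le{\rm U}(d)$ be a closed subgroup with semisimple Lie algebra. Every closed subgroup $H$ sufficiently close to $K$ in the Hausdorff metric is conjugate to $K$.
\end{lemma}
\begin{proof}
By the theorem of Montgomery and Zippin \cite{MZ}, $H$ is conjugated into $K$ by an element close to $1$. So assume that $H\le K$. In a fixed finite-dimensional representation of $K$, a sufficiently dense subgroup has the same invariants as $K$. Apply this to the orthogonal projection of ${\rm Lie}\,K$ onto ${\rm Lie}\,H$. It follows that $H^\circ$ is one of the finitely many connected closed normal subgroups of $K$. By Jordan's theorem, a compact Lie group with nonabelian identity component is not a limit of finite subgroups. Applied to $K/H^\circ$, this gives $H^\circ=K^\circ$. As $H$ meets every component of $K$, we have $H=K$.
\end{proof}

\begin{lemma}\label{small}
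Let $\sigma$ be an irreducible representation of $G_1$ whose image has semisimple Lie algebra. There is $\delta=\delta(\sigma)>0$ such that $\gamma(\sigma\otimes\bar\rho)<\delta\gamma_0$ for at most one irreducible representation $\rho$ of $G_2$. If $\rho$ exists, then $\rho(G_2)\cong\sigma(G_1)$.
\end{lemma}
\begin{proof}
Let $d=\dim\sigma$ and $d'=\dim\rho$, and take $T$ with $\|T\|^2=d$ and $\E(T)<\delta\gamma_0d$. Apply Lemma~\ref{polar} to $T$ and, with the groups interchanged, to $\sqrt{d'/d}\,T^*$. Comparing ranks gives $d-d'\le4\delta d$ and $d'-d\le4\delta d'$. So for small $\delta$ we have $d=d'$, and $T$ is within $2\sqrt{\delta d}$ of a unitary matrix. Conjugating $\rho$, we take that matrix to be $I$.

If $(\rho',T')$ is a second such pair, then $T^*T'$ is a vector of $\rho\otimes\bar\rho'$ which is close to $I$ and has energy $O_d(\delta\gamma_0)$. By \eqref{poincare}, $\rho\otimes\bar\rho'$ has an invariant vector. Thus $\rho\cong\rho'$.

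Next put $f(y)=\min_{x\in G_1}\|T\rho(y)-\sigma(x)T\|$. Then $|f(g_2^{-1}y)-f(y)|\le\|gT-T\|$ for all $g\in G$, so $f$ has variance at most $\delta d$ on $G_2$. Also $f(1)=0$, and $f$ is a $2$-Lipschitz function of $\rho(y)$. In any closed subgroup of ${\rm U}(d)$, a ball of radius $t\le1$ has measure $\gg_dt^{d^2}$, by a covering argument. Hence $\sup f$ tends to $0$ with $\delta$, at a rate depending only on $d$. The same holds with the groups interchanged. So $\rho(G_2)$ is Hausdorff close to $\sigma(G_1)$, and Lemma~\ref{isolated} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (3) implies (1). If there is a common nontrivial quotient, the Haar measure of the fibre product has Haar marginals and no gap. Together with Proposition~\ref{abelian} in the appendix, this shows that (1) implies (2).

Assume (2). We show that $\gamma(\pi\otimes\bar\rho)\gg_{G_1,e}\gamma_0$ whenever $\pi\otimes\bar\rho$ is nontrivial. Applied to $\mu^{(2)}$, this gives (3). Let $\Sigma$ be as in Lemma~\ref{finite}. As there is no common quotient, Lemma~\ref{small} gives $\gamma_\Sigma\gg_{G_1}\gamma_0$. So Proposition~\ref{test} settles the case $\dim\pi>1$. If $\dim\pi=1<\dim\rho$, all the operators $T$ have rank at most one. Lemma~\ref{polar} with the groups interchanged then gives $\gamma(\pi\otimes\bar\rho)\ge\gamma_0/8$.

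There remain characters $\chi\otimes\psi$ with both factors nontrivial. One of them, say $\chi$, has order $j\le e$. Then $\psi^j\ne1$, since otherwise the groups have a common quotient of prime order. Therefore $j^2\gamma(\chi\otimes\psi)\ge\gamma(1\otimes\psi^j)\ge\gamma_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dense}]
Compute $\gamma$ for $\mu^{(2)}$, and add the finitely many nontrivial characters of $G_1$ to $\Sigma$. By density, each $\gamma(\sigma\otimes\bar\rho)$ with $\sigma\in\Sigma$ is positive. By Lemma~\ref{small}, all but finitely many of them are bounded below. Hence $\gamma_\Sigma>0$, and Proposition~\ref{test} completes the proof.
\end{proof}

\section{Almost invariant measures and approximate subgroups}

In this section $Q$ is any nontrivial finite quotient of $G$. The first lemma is a form of the argument of \cite{ABS}.

\begin{lemma}\label{heat}
Suppose that $Q$ has an irreducible representation $\pi$ of dimension $d>1$ with $\gamma(\pi)\le\eps$, where $\eps>0$. Then some probability measure $\nu$ on $Q$ satisfies
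\[
\partial(\nu)\ll\sqrt{\eps\log|Q|/\log d},\qquad \ent(\nu)\le\log(4|Q|/\sqrt d).
\]
\end{lemma}
\begin{proof}
Use normalized measure on $Q$. Let $\Delta f=f-\mu*f$, and consider the probability densities $u_t=e^{-t\Delta}(|Q|1_{\{1\}})$. Since $\pi$ has multiplicity $d$ in $L^2(Q)$, we have $\|u_t\|_2^2=\tr e^{-2t\Delta}\ge\sqrt d$ for $t\le t_0=(\log d)/4\eps$. The function $\log\|u_t\|_2^2$ starts at $\log|Q|$ and has derivative $-2\E(u_t)/\|u_t\|_2^2$. So some $u=u_t$ with $t\le t_0$ satisfies $\E(u)\le\|u\|_2^2\log|Q|/2t_0$.

Put $f=(u-\|u\|_2^2/4)_+$. Then $\E(f)\le\E(u)$ and $\|f\|_2^2\ge\|u\|_2^2/2$, and the support of $f$ has measure at most $4/\sqrt d$. Take $\nu$ proportional to $f^2$ and use \eqref{cheeger}.
\end{proof}

\begin{proposition}\label{approx}
Let $\nu$ be a probability measure on $Q$ with $\partial(\nu)\le\eps$, and let $M\ge4$ be an integer. There are a random element $Z$ of $Q$ and a symmetric set $A\subseteq Q$ such that, for all $k\ge1$,
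\[
\partial(Z)\le2M^M\eps,\qquad\PP(Z\notin A)\le\frac{40}{\sqrt M},\qquad\log|A^k|\le\ent(\nu)+\frac{k+5}{\sqrt M}\log|Q|.
\]
\end{proposition}
\begin{proof}
Put $\eta=(\log|Q|)/M$ and $h(t)=\min\{\ent(X):\partial(X)\le t\}$. There is $t=M^j\eps$ with $0\le j<M$ and $h(Mt)\ge h(t)-\eta$. Write $h=h(t)\le\ent(\nu)$.

\emph{Conditioning.} Let $\partial(X)\le2t$, let $X'$ be an independent copy of $X$, and put $W=X^{-1}X'$. Translating $X$ and $X'$ on the left by the same element preserves $W$. So the conditional laws of $X$ satisfy $\Ex\,\partial(X|W)\le2\partial(X)\le4t$. By Markov's inequality, $\partial(X|W)\le Mt$ with probability at least $1-4/M$. Hence
\begin{equation}\label{double}
\ent(X|W)\ge h-5\eta,\qquad\ent(W)=2\ent(X)-\ent(X|W)\le2\ent(X)-h+5\eta.
\end{equation}

\emph{The variable $Z$.} Now take $X$ with $\partial(X)\le t$ and $\ent(X)=h$. Let $(X_1,X_1')$ and $(X_2,X_2')$ be copies of $(X,X')$ with the same value of $W$, and independent given that value. Put
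\[
Z=X_1X_2^{-1}=X_1'X_2'^{-1}.
\]
Then $Z$ is symmetric and $\partial(Z)\le\Ex\,\partial(X|W)\le2t$. By submodularity,
\[
\ent(Z)\le\ent(X_1,X_2)+\ent(X_1',X_2')-\ent(X_1,X_1',X_2,X_2')\le4h-(2h+\ent(X|W))\le h+5\eta.
\]
Let $Z_1,Z_2,\dots$ be independent copies of $Z$. Applying \eqref{double} to $Z$ gives $\ent(Z)\ge h-5\eta$ and $\ent(Z_1Z_2)\le h+15\eta$. Applying it to $Z_1Z_2$ gives $\ent(Z_1Z_2Z_3Z_4)\le h+35\eta$. Thus
\begin{equation}\label{triple}
\ent(Z_1Z_2Z_3)\le\ent(Z)+40\eta.
\end{equation}

\emph{The set $A$.} For $Y$ independent of the $Z_i$, put $N(Y)=\ent(Z_1YZ_2)-\ent(Z)\ge0$. We claim that
\begin{equation}\label{subadd}
N(YY')\le N(Y)+N(Y')\quad\text{for \emph{every} joint law of }(Y,Y').
\end{equation}
Put $U=Z_1Y$ and $V=Y'Z_2$. Each of the pairs $(U,V)$ and $(UZ_3,Z_3^{-1}V)$ determines $UV$, and together they determine $(U,V,Z_3)$. Since $Z_3$ is independent of $(U,V)$, submodularity gives $\ent(UV)+\ent(Z_3)\le\ent(UZ_3)+\ent(Z_3^{-1}V)$. This is \eqref{subadd}.

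Let $\omega$ be the law of $Z_1Z_2Z_3$, and define
\[
n(y)=-\Ex\log\omega(Z_1yZ_2)-\ent(Z),\qquad A=\{y:n(y)\le\eta\sqrt M\}.
\]
This set is symmetric. By Gibbs' inequality, $N(Y)\le\Ex\,n(Y)$ for every $Y$, and in particular $n\ge0$. By \eqref{triple}, $\Ex\,n(Z)\le40\eta$, so $\PP(Z\notin A)\le40/\sqrt M$. Finally, a uniform element $Y$ of $A^k$ can be written as a product of $k$ dependent random elements of $A$. By \eqref{subadd}, $\log|A^k|\le\ent(Z)+N(Y)\le h+5\eta+k\eta\sqrt M$.
\end{proof}

\section{Bounded generation in matrix rings}\label{s:ring}

In this section and the next, objects depend on an index tending to infinity, and assertions are made for large values of that index. Constants, and parameters such as $\eps$, do not depend on it. A \emph{bounded} quantity may depend on these parameters.

Let $\Pi$ be a nonempty finite set of primes, and let $q=\prod_{p\in\Pi}p^{n_p}$ with $\min n_p\to\infty$. Thus $r=\prod_{p\in\Pi}p$ and $2^{|\Pi|}$ are $q^{o(1)}$. For $S\subseteq\Pi$ put
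\[
q_S=\prod_{p\in S}p^{n_p},\qquad w(S)=\frac{\log q_S}{\log q},\qquad q(S,\eps)=\prod_{p\in S}p^{\lceil\eps n_p\rceil}=q^{\eps w(S)+o(1)}.
\]
We call $w(S)$ the \emph{weight} of $S$. Let $R=\prod_{p\in\Pi}R_p$, where $R_p$ is a full matrix ring over the integers of a finite extension of $\Q_p$, of $\Z_p$-rank at most $D$. The two-sided ideals of $R_p$ are generated by powers of a uniformizer. So, for additive generators $e_1,\dots,e_D$ of $R_p$ over $\Z_p$,
\begin{equation}\label{ideal}
x\in R_p\setminus p^mR_p\quad\Longrightarrow\quad p^mR_p\subseteq\textstyle\sum_lR_pxe_l.
\end{equation}

For $B\subseteq R$, let $\gen B_k$ be the set of values of expressions in at most $k$ elements of $B\cup\{0\}$, counted with repetition, formed by addition, subtraction and multiplication. A set is \emph{covered modulo $u$} if it lies in $\gen B_k+uR$ for a bounded $k$. We assume the following, with constants $0<c<1$, $C$ and $t$.
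\begin{enumerate}
\item[(R1)] Some random element $T$ of $B$ satisfies $\ent(T\bmod u)\ge c\log u-C\log r$ for all $u\mid q$.
\item[(R2)] For every $\delta>0$ there are a bounded $s$ and a random element $a$ of $\gen B_s$ such that, for each $p\in\Pi$, the law of $a\bmod p^{K_p}$ is within $\delta$ of a $p^tR_p$-invariant law. Here either $K_p=n_p$ for all $p$, or $\Pi=\{p\}$ and $K_p\to\infty$.
\end{enumerate}

\begin{proposition}\label{ring}
For every $\eps>0$ there is $u\mid q$ with $u\le q^\eps$ such that $uR$ is covered modulo $q$.
\end{proposition}

\subsection{Dense sets and random multipliers}
By the first lemma, it suffices to show that some $\gen B_k$ has density at least $q^{-\eps}$ modulo $q$. For $\Z/q\Z$, compare \cite[\S3]{TZ}.

\begin{lemma}\label{cover}
Let $m\mid q$, and let $E\subseteq R/mR$ have density at least $1/\kappa$. Then $\gen E_{O_D(1)}$ contains $uR/mR$ for some $u\mid m$ with $u\le\kappa^8$.
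\end{lemma}
\begin{proof}
Choose $v\mid m$ and a coset $x+vR$ to maximize $v^{-1/4}$ times the density of $E$ in the coset. Comparison with $v=1$ gives $v\le\kappa^4$. Let $X,X'$ be independent and uniform on $\{y\bmod m/v:x+vy\in E\}$. By maximality, for $f\mid m/v$ the law of $X\bmod f$ is at most $f^{1/4}$ times the uniform law.

Let $\chi$ be an additive character of order $f$. The subgroup $\{y:\chi(yR)=1\}$ lies in $\ker\chi$, so it has index at least $f$. Multiplying the operator with kernel $\chi(yy')$ on $L^2(R/fR)$ by its adjoint, we see that its norm is at most $f^{-1/2}$. Hence $|\Ex\chi(XX')|\le f^{-1/4}$. There are at most $f^D$ characters of order $f$, and $\sum_{f\ge2}f^{-2}<1$. By Fourier inversion, a sum of $4D+8$ independent copies of $XX'$ takes every value modulo $m/v$. As $vX,vX'\in E-x$, and $x$ may be chosen in $E$, we can take $u=\gcd(v^2,m)$.
\end{proof}

\begin{lemma}\label{hash}
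Given an integer $M\ge2$, there are $k$, $\delta>0$ and $m_0$, depending only on $M,c,D,t$, with the following property. Let $m\ge m_0$ and $N=Mm$. Let $(T_j,F_j)$, $1\le j\le k$, be independent identically distributed pairs with $T_j\in R_p$ and $\ent(T_j\bmod p^m\mid F_j)\ge\frac c2m\log p$. Let the multipliers $a_{jl},b_{jl}\in R_p$ be independent of these and of each other, with laws modulo $p^N$ within $\delta$ of $p^tR_p$-invariant laws. Then
\begin{equation}\label{Y}
Y=\sum_{j=1}^k\sum_{l=0}^Da_{jl}T_jb_{jl}
\end{equation}
satisfies $\ent\big(Y\bmod p^N\mid(a_{jl}),(b_{jl}),(F_j)\big)\ge\log|R_p/p^NR_p|-4Dm\log p$.
\end{lemma}
\begin{proof}
The entropy in question is an average, over the multipliers modulo $p^N$, of a quantity in $[0,DN\log p]$. Take $\delta=1/(2k(D+1)M)$. At a cost of $Dm\log p$, we may then assume that the multipliers have invariant laws. Their joint law is now at most $p^{O(1)}$ times the uniform law, with an exponent independent of $m$.

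Let $x\notin p^mR_p$, let $a,b$ be uniform, and let $\chi$ be a character of order $p^i$. Then $\Ex\chi(axb)=p^{-e}$, where $p^e$ is the index of the subgroup $\{b:\chi(R_pxb)=1\}$. This subgroup contains $p^eR_p$, so $i\le e+m$ by \eqref{ideal}. By Fourier inversion, a sum of $D+1$ independent copies of $axb$ has density, modulo $p^N$, at most
\[
p^{Dm}+\sum_{i>m}p^{Di-(D+1)(i-m)}\le2p^{Dm}.
\]

Resample each $T_j$ independently given $F_j$ to get $T_j'$, and form $Y'$ with the same multipliers. Put $I_j=-\log\PP(T_j'\equiv T_j\bmod p^m\mid T_j,F_j)$. Using the last bound with $x=T_j-T_j'$, we get
\[
\theta:=\PP\big(Y'\equiv Y\bmod p^N\mid(T_j),(F_j)\big)\le e^{-\sum I_j}+\frac{p^{Dm+O(1)}}{|R_p/p^NR_p|}.
\]
By Jensen's inequality in the multipliers, the entropy in question is at least $-\Ex\log\theta$.

The $I_j$ are independent and nonnegative, with mean at least $\frac c2m\log p$. Also $\PP(I_j>Dm\log p+y)\le e^{-y}$. So for large $m$ we have $I_j\ge\frac c4m\log p$ with probability at least $c/5D$. Choose $k=k(M,c,D)$ so that $\sum I_j\ge DN\log p$ with probability at least $1-1/M$. On this event $-\log\theta\ge\log|R_p/p^NR_p|-(Dm+O(1))\log p$, and its complement costs at most $Dm\log p$. The total loss is $(3Dm+O(1))\log p$.
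\end{proof}

\subsection{One prime}
\begin{proof}[Proof of Proposition~\ref{ring} when $\Pi=\{p\}$]
Write $n=n_p$ and $K=K_p$. By (R2), the support of $a$ fills more than half of a coset of $p^tR$ modulo $p^K$. Taking differences, we see that $p^tR$ is covered modulo $p^K$.

\emph{Elements of every valuation.} Let $J_k$ be the set of $j$ such that $\gen B_k$ meets $p^j(1+pR)$. Then $J_k+J_{k'}\subseteq J_{k+k'}$. Suppose that $x\in B-B$ lies in $p^iR\setminus p^{i+1}R$. By \eqref{ideal}, $p^{i+2t+1}=\sum_{l\le D}y_lxy_l'$ with $y_l,y_l'\in p^tR$. Approximating these factors modulo $p^{t+2}$ shows that $i+2t+1\in J_{k_1}$, for a bounded $k_1$. By (R1), at least $(cm-C)/D$ values $i<m$ occur in this way, for every $m\le n$. We may also assume that $[t,K)\subseteq J_{k_1}$. Thus $\{i\ge0:i+2t+1\in J_{k_1}\}\cup[n,\infty)$ contains $0$ and has Schnirelmann density at least $c/2D$. By Schnirelmann's theorem it is a basis of bounded order. So there are bounded $k_2$ and $C'$ such that $\gen B_{k_2}$ contains some $z_j\in p^jR^\times$ for every $j\in[C',n)$.

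\emph{Entropy at almost every scale.} Write $\ent_i^l(X)=\ent(X\bmod p^{i+l}\mid X\bmod p^i)$. Adding an independent variable to $X$ does not decrease this quantity. Fix a small $\eps>0$, and take $M=\lceil1/\eps\rceil$, $m=m_0$ and $N=Mm$ in Lemma~\ref{hash}. By (R1) and the chain rule, the set
\[
I=\{0\le i\le\eps n:\ent_i^m(T)\ge\tfrac c2m\log p\}
\]
has size $\gg_\eps n$. Form $Y$ as in \eqref{Y} from independent copies of $T$ and $a$. For $i\in I$, write $T=F+p^iT^\flat$, where $F$ is a fixed representative of $T\bmod p^i$. Since $N\le K$, Lemma~\ref{hash} applies to $(T^\flat,F)$ and gives $\ent_i^N(Y)\ge(1-4D\eps)N\log|R/pR|$.

A given integer in $[\eps n+C',n)$ lies in $I+j$ with probability at least $|I|/n$, when $j$ is uniform in $[C',n)$. Hence boundedly many translates $I+j_\sigma$ cover all but $3\eps n$ integers in $[0,n)$. Put $Y^*=\sum_\sigma z_{j_\sigma}Y_\sigma$, with independent copies $Y_\sigma$ of $Y$. Since $\ent_{i+j}^N(z_jY)=\ent_i^N(Y)$,
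\[
\ent(Y^*\bmod p^n)\ge\frac1N\sum_{i=0}^{n-N}\ent_i^N(Y^*)\ge(1-4\eps)(1-4D\eps)\log|R/p^nR|.
\]
The variable $Y^*$ takes values in $\gen B_k$ for a bounded $k$. Now apply Lemma~\ref{cover}.
\end{proof}

\subsection{Many primes}
We say that $x\in R$ is \emph{$\eps$-visible} at $p$ if $x_p\notin p^{\lceil\eps n_p\rceil}R_p$. In this subsection $0<\eps\le1/2$ and $\tau>0$ are fixed.

\begin{lemma}\label{visible}
Let $w(U)\ge\tau$, and let $u\mid q$ with $u\le q^{c\tau\eps/4D}$. Then some $b\in(B-B)\cap uR$ is $\eps$-visible on a subset of $U$ of weight at least $c\tau/2D$.
\end{lemma}
\begin{proof}
By (R1), $B$ has at least $q^{c\tau\eps-o(1)}$ residues modulo $q(U,\eps)$. So the part of $B$ in some class modulo $u$ has at least $q^{3c\tau\eps/4-o(1)}$ of them. Subtract one of its elements. At most $2^{|\Pi|}q^{c\tau\eps/2+o(1)}$ residues are visible on a subset of $U$ of weight less than $c\tau/2D$ and nowhere else in $U$.
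\end{proof}

For the rest of the section we assume that $K_p=n_p$ in (R2).

\begin{lemma}\label{portion}
There is $c_1=c_1(c,D)>0$ such that every $U$ with $w(U)\ge\tau$ has a subset $S$ with $w(S)\ge c_1w(U)$ for which $q(S,\eps)R$ is covered modulo $q_S$.
\end{lemma}
\begin{proof}
Put $M=128D$, $m_p=\lceil\eps n_p/M\rceil$ and $N_p=Mm_p$. Go through $U$ in increasing order. Let $u_{<p}$ be the product of $p'^{N_{p'}}$ over the primes $p'$ selected before $p$, and select $p$ if
\[
\ent(T\bmod p^{m_p}\mid T\bmod u_{<p})\ge\tfrac c2m_p\log p.
\]
Let $S_0$ be the selected set and $u_0=\prod_{S_0}p^{N_p}$. Then
\[
\ent\Big(T\bmod\prod_Up^{m_p}\Big)\le D\log u_0+\frac c2\sum_Um_p\log p.
\]
So (R1) gives $w(S_0)\ge cw(U)/2DM-o(1)$.

Form $Y$ as in \eqref{Y}. The multipliers and the $T_j\bmod u_{<p}$ determine $Y\bmod u_{<p}$. So the chain rule and Lemma~\ref{hash} give
\[
\ent(Y\bmod u_0)\ge\log|R/u_0R|-\tfrac1{32}\log u_0.
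\]
By Lemma~\ref{cover}, $uR$ is covered modulo $u_0$ for some $u\le u_0^{1/4}$. Let $S=\{p\in S_0:v_p(u)\le N_p/2\}$. Then $w(S)\ge w(S_0)/2-o(1)$, so we can take $c_1=c/5DM$.

Put $v=\prod_Sp^{N_p/2}$, which divides $q(S,\eps)$. Then $vR$ is covered modulo $v^2$. Multiplying by powers of an element congruent to $v$ modulo $v^2$ shows that $v^jR$ is covered modulo $v^{j+1}$ for each bounded $j$. Since $q_S\mid v^{\lceil2/\eps\rceil}$, successive approximation covers $vR$ modulo $q_S$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{ring} when $K_p=n_p$]
Call $\sigma\in[0,1)$ \emph{attainable} if, for every $\eps>0$, there are a bounded $k$ and a set $S$ with $w(S)\ge\sigma$ such that $\gen B_k$ has density at least $q^{-\eps}$ modulo $q_S$. Clearly $0$ is attainable. We show that if $\sigma$ is attainable, then so is $\sigma+c_2(1-\sigma)$, where $c_2=cc_1/80D$. The attainable numbers then approach $1$, and Lemma~\ref{cover} finishes the proof.

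Fix $\eps$, and put $\tau=(1-\sigma)/2$ and $\eps'=c\tau\eps/32D$. Take $S$ as in the definition for $\sigma$ and $\eps'$. We may assume that $U=\Pi\setminus S$ has weight at least $\tau$, since otherwise $S$ itself will do. By Lemma~\ref{cover}, there is $u\mid q_S$ with $u\le q^{8\eps'}$ such that $V=uR/q_SR$ has a section $\psi:V\to\gen B_{k'}$, with $k'$ bounded. By Lemma~\ref{visible}, some $b\in(B-B)\cap uR$ is $\eps$-visible on a set $U_1\subseteq U$ of weight at least $c\tau/2D$. For independent uniform $z,z'\in V$, consider
\[
x_1=\psi(z)+\psi(z')-\psi(z+z'),\qquad x_2=b+\psi(z)-\psi(z+b).
\]
Both vanish modulo $q_S$.

Let $p\in U_1$, and suppose that $x_1$ is visible at $p$ with probability less than $1/10$. We argue as in \cite{BLR}, working modulo $p^{\lceil\eps n_p\rceil}$. For fixed $y\in V$,
\[
\psi(y+z)+\psi(z')\equiv\psi(y+z+z')\equiv\psi(z)+\psi(y+z')
\]
with probability greater than $4/5$. So $\psi(y+z)-\psi(z)$ takes a single value $\phi(y)$ with probability greater than $4/5$. A union bound shows that $\phi$ is additive. As $p\nmid|V|$, it is zero. Thus $x_2\equiv b$, and $x_2$ is visible at $p$, with probability greater than $4/5$.

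By averaging, some value $x$ of $x_1$ or $x_2$ is visible on a set $U_2\subseteq U_1$ of weight at least $w(U_1)/20$. Lemma~\ref{portion} gives $S'\subseteq U_2$ with $w(S')\ge c_2(1-\sigma)$ such that $vR$ is covered modulo $q_{S'}$, where $v=q(S',\eps)$. Consider the sums $\sum_{l\le D}y_lxy_l'$, with $y_l,y_l'$ taken from the set that covers $vR$. They vanish modulo $q_S$, and by \eqref{ideal} they cover $v^3R$ modulo $q_{S'}$. Adding them to $\gen B_k$ gives density at least $q^{-\eps'}v^{-3D}\ge q^{-(3D+2)\eps}$ modulo $q_{S\cup S'}$. Since $\eps$ is arbitrary, the claim follows.
\end{proof}

\section{Proof of Theorem~\ref{criterion}}

Condition (1) is clearly necessary. So is (2), because $\mu^{(2\ell)}(N)\le[G:N]^{-1}+\lambda(\mu)^{2\ell}$ for open normal subgroups $N$.

Assume (1) and (2). They also hold for $\mu^{(2)}$, since $\mu^{(2\ell)}(N)$ is non-increasing in $\ell$. It therefore suffices to prove that $\gamma(G)>0$. By (L1), we have $\gamma(G/G[K])>0$ for all $K$, and (2) holds for the subgroups $G(q)$.

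\begin{lemma}\label{initial}
There are $c',C'>0$ such that every random element $Z$ of $G$ with $\partial(Z)\le c'$ satisfies $\ent(Z\bmod G(u))\ge c'\log u-C'$ for all $u$.
\end{lemma}
\begin{proof}
Let $\nu$ be the law of $Z\bmod G(u)$, let $h=\ent(\nu)$, and use counting measure. The atoms of size at least $e^{-2h}$ carry at least half of the mass. So $f=(\sqrt\nu-e^{-h}/2)_+$ has $\|f\|_2^2\ge1/8$, energy at most $\partial(Z)/2$, and support of size at most $4e^{2h}$. By Jensen's inequality for the spectral measure of $f$,
\[
(1-4\partial(Z))^{2\ell}\|f\|_2^2\le\langle\mu^{(2\ell)}*f,f\rangle\le\mu^{(2\ell)}(G(u))\|f\|_1^2\le4e^{2h}\mu^{(2\ell)}(G(u))\|f\|_2^2.
\]
Now take $\ell$ from condition (2).
\end{proof}

Suppose that there is a sequence of nontrivial irreducible representations $\pi$ with $\gamma(\pi)\to0$. We derive a contradiction in each of two cases:
\begin{enumerate}
\item[(a)] the conductors $q$ are prime powers;
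\item[(b)] $\inf_p\gamma(G_p)>0$.
\end{enumerate}
This proves the theorem, since the impossibility of (a) is the hypothesis of (b). In both cases $q\to\infty$, by (1).

\subsection*{The approximate subgroup}
Apply Lemmas~\ref{quasi} and~\ref{heat} to $Q=G/G(q)$, and then Proposition~\ref{approx} with $M\to\infty$ slowly. Condition $Z$ to lie in $A$, and add $1$ to $A$. Lift $A$ to its preimage in $G$, and lift $Z$ uniformly along the fibres. We obtain a symmetric $G(q)$-invariant set $A\ni1$ and a random element $Z\in A$ with
\begin{equation}\label{sparse}
\partial(Z)\to0,\qquad{\rm Haar}(A^k)\le q^{-\alpha/2+o(1)}\quad\text{for every fixed }k.
\end{equation}
By \eqref{equi}, if $K\to\infty$ slowly enough, then $Z\bmod G[K]$ is $o(1)$-close to Haar measure. In particular,
\begin{equation}\label{onto}
A^2G[K]=G.
\end{equation}
Write $q=\prod p^{n_p}=q'q''$, where $q'$ is the part supported on $\Pi=\{p:n_p>K\}$. Then $G[K]\subseteq G(q'')$, and $\Pi\ne\emptyset$ by \eqref{sparse} and \eqref{onto}.

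We use the notation of \S\ref{s:ring} for the modulus $q'$, with $B=\Ad(A)\subseteq R$ and $T=\Ad(Z)$. Lemma~\ref{initial} and (L3) give (R1). Let $a$ be a sum of $s$ independent copies of $T$. In case (b), \eqref{equi} shows that each $Z_p$ is $o(1)$-close to Haar measure, uniformly in $p$. So Lemma~\ref{smooth} gives (R2) with $K_p=n_p$. In case (a) it gives (R2) with $K_p=K$. Thus Proposition~\ref{ring} applies.

\subsection*{Elements of intermediate depth}
Fix a small $\eps>0$ and put $\eta=c\eps^2/5D$, with $c$ from (R1). The proof of Lemma~\ref{visible} is a count of cosets, so by Lemma~\ref{initial} it applies equally to $A\subseteq G$. It shows that if $w(U)\ge\eps$, then some $y\in A^2\cap G(q(\Pi,\eta))$ satisfies $y_p\notin G_p(\lceil\eps n_p\rceil)$ on a subset of $U$ of weight at least $c\eps/2D$.

Repeating this, we find boundedly many such elements $y_1,\dots,y_s$ and a set $S$ with $w(S)\ge1-\eps$ such that, for $p\in S$, the number
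\[
m_p=\max\{m:y_{i,p}\in G_p(m)\text{ for all }i\}
\]
lies in $[\eta n_p,\eps n_p]$. Put $v=\prod_Sp^{m_p}\le q^\eps$ and $J=\lceil1/\eta\rceil$, so that $v\mid q_S\mid v^J$. Let $L=\prod_SL_p/vL_p$. By (L1), for $j\ge1$ the maps
\[
\Lambda_j:G(v^j)\to L,\qquad\Lambda_j(g)=(v^{-j}\log g_p)_{p\in S}
\]
are equivariant surjective homomorphisms with kernel $G(v^{j+1})$. They satisfy $\Lambda_{j+1}([g,h])=[\Lambda_1(g),\Lambda_j(h)]$.

\subsection*{Filling the layers}
Say that a subset of $L$ is \emph{reached at level $j$} if it lies in $\Lambda_j(A^k\cap G(v^j))$ for a bounded $k$. Say that it is \emph{strongly} reached if this holds with $G(q''v^j)$ in place of $G(v^j)$. By Proposition~\ref{ring}, $uR$ is covered modulo $q'$ for some $u\le q^{\eps\eta^2}$. Both notions are stable under bounded sums, negation and $\Ad(A)$, and therefore under multiplication by $uR$. Note also that if $\xi\in L_p\setminus p^mL_p$, then $R_p\xi\supseteq p^mL_p$.

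At each $p\in S$, some $\Lambda_1(y_i)$ is nonzero modulo $p$. Hence $urL$ is reached at level $1$. By (L3), $\Ad(G_p)$ is nontrivial modulo $p^{D+2}$. So \eqref{onto} provides $y_0\in A^2\cap G(q'')$ with $\Ad y_0\not\equiv1\bmod p^{D+2}$ for all $p\in\Pi$. For $g\in G(v)$ we have $[y_0,g]\in G(q''v)$ and $\Lambda_1([y_0,g])=(\Ad y_0-1)\Lambda_1(g)$. Thus $(\Ad y_0-1)urL$ is strongly reached at level $1$. Multiplying by $uR$, so is $u^2r^{D+3}L$.

Put $u_1=u^2r^{2D+3}$. By (L2), every element of $r^DL$ is a sum of $D$ brackets. Taking commutators, we find by induction that $u_1^jL$ is strongly reached at level $j$, for $1\le j<J$.

\subsection*{The conclusion of the proof}
Choose representatives for $u_1^jL$ at each level $j$, and multiply one from each level in order. The products are distinct modulo $G(v^J)$. So for a bounded $k$, the set $A^k\cap G(q'')$ has density at least $v^{-D}u_1^{-DJ^2}$ in $G(q'')/G(q''v^J)$. By \eqref{onto}, $A^{k+2}$ has at least this density in $G/G(q''v^J)$, and hence in its quotient $G/G(q''q_S)$. Since $[G(q''q_S):G(q)]\le q^{D\eps}$ and $J\le2/\eta$,
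\[
{\rm Haar}(A^{k+2})\ge q^{-10D\eps-o(1)}.
\]
For $\eps<\alpha/20D$, this contradicts \eqref{sparse}. \qed

\section{Proof of Theorem~\ref{global}}

We first deal with abelian normal subgroups.

\begin{proposition}\label{extension}
Let $G$ be a coherent product with $\gamma(G/G[K])>0$ for all $K$. Let $V=\prod V_p$, where $V_p$ is a closed normal subgroup of $G_p$ isomorphic to a finite power of $\Z_p$. Suppose that for some $K$, each $G_p(K)$ acts trivially on $V_p/p^2V_p$. If $\gamma(G/V)>0$, then $\gamma(G)>0$.
\end{proposition}
\begin{proof}
We may take $K>D$. Put $N=G[K]$, so that $\gamma(G/[N,N])>0$ by \eqref{comm}. For a character $\xi$ of $V$, call a function $F$ on $G$ \emph{$\delta$-flat of type $\xi$} if
\[
|F|\le1,\qquad\|1-|F|\|_2^2\le\delta,\qquad\E(F)\le\delta,\qquad F(xz)=\xi(z)F(x)\quad(z\in V).
\]
In that case $F_a(x)=F(xa)\overline{F(x)}$ is $4\delta$-flat of type $\xi_a(z)=\xi(a^{-1}za)\overline{\xi(z)}$, for every $a\in G$.

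Suppose that $\gamma(G)=0$. Decompose $L^2(G)$ under right translation by $V$, which commutes with the left action of $G$. Since $\gamma(G/V)>0$, there are unit vectors $f_0$ of arbitrarily small energy which transform by a nontrivial character $\chi$ of $V$. The function $|f_0|$ is defined on $G/V$, so it is close to $1$ by \eqref{positive}. Hence $f=f_0/\max(1,|f_0|)$ is $\delta$-flat of type $\chi$, with $\delta$ as small as we like.

We claim that there is a $4\delta$-flat function $F$ whose type $\xi$ is nontrivial and fixed by $N$. If $N$ fixes $\chi$, take $F=f$. Otherwise choose $p$ and the largest $m\ge K$ such that some $a\in G_p(m)$ moves $\chi$, and take $F=f_a$. Its type $\xi=\chi_a$ is nontrivial, and it is trivial on $V_{p'}$ for $p'\ne p$. On $V_p$ we have $\xi=\chi\circ(\theta-1)$, where $\theta\in1+p^2\End(V_p)$ is conjugation by $a^{-1}$. Now $a^p\in G_p(m+1)$ fixes $\chi$, and $1+\theta+\dots+\theta^{p-1}$ is $p$ times an automorphism. So $\xi$ is trivial on $pV_p$, and the claim follows.

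For $b\in N$, the function $F_b$ is defined on $G/V$. By \eqref{poincare}, $|\int F_b|^2\ge3/4$ if $\delta$ is small. Let $F^\tau$ be the isotypic components of $F$ under right translation by $N$, and let $F'$ be the sum of those with $\dim\tau=1$. Schur orthogonality gives
\[
\frac34\le\int_N\Big|\int_GF_b\Big|^2db\le\sum_\tau\frac{\|F^\tau\|_2^4}{\dim\tau}\le\|F'\|_2^2+\frac12.
\]
The function $F'$ is defined on $G/[N,N]$ and has energy at most $4\delta$. Its mean is that of $F$, which is zero because $\xi\ne1$. Thus $\gamma(G/[N,N])\le16\delta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Let $\G$ be the Zariski closure of $\Gamma$, and let $q_0$ be the product of the primes outside $V_\Gamma$. We may assume that $\Gamma$ is infinite.

\emph{Step 1: Reductions.} The conclusion does not depend on the generating set, passes to quotients, and follows from the conclusion for a subgroup of finite index \cite[Appendix A]{GMM}. We make the usual reductions of \cite[\S2.3]{G2}. A subgroup of finite index lifts to the simply connected cover of $\G^\circ$, and the lift is bounded at the same places. So we may assume that $\G$ is connected, perfect and simply connected. After a conjugation, $\Gamma\subseteq\GL_n(\Z[1/q_0])$. By strong approximation \cite[Theorem 5.4]{N}, the closure $G$ of $\Gamma$ in $\prod_{p\nmid q_0}\G(\Z_p)$ is open. Passing again to finite index, we may assume that $G$ is a coherent product. Theorem~\ref{bounded} gives $\gamma(G/G[K])>0$ for all $K$. We prove that $\gamma(G)>0$ by induction on the dimension of the unipotent radical.

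\emph{Step 2: Semisimple groups.} Here $\G=\prod_j{\rm Res}_{\kk_j/\Q}\HH_j$, with $\HH_j$ simply connected and absolutely almost simple. Shrinking finitely many $G_p$, we may assume that $G$ is a product of open subgroups of the groups $\HH_j(\OO_v)$, where $v$ ranges over the finite places of $\kk_j$ prime to $q_0$. Divide the pairs $(j,v)$ into finitely many classes, each having a single $j$ and at most one place above each prime. This writes $G=S_1\times\dots\times S_m$, where each $S_i$ is a simple coherent product.

Each $S_i$ satisfies condition (1) of Theorem~\ref{criterion}, since its congruence filtration agrees with that of $G$ at almost all primes. For condition (2), let $g\ne1$ be a product of $2\ell$ generators in $\HH_j(\kk_j)$, and let $b$ be a common denominator for the generators. A nonzero entry of $b^{2\ell}(g-1)$ is an algebraic integer whose norm has absolute value at most $e^{C\ell}$. If $g\equiv1\bmod q$ in $S_i$, this norm is divisible by $q$. Take the largest $\ell$ with $e^{C\ell}<q$. Then the probability in (2) is a return probability in the image of $\Gamma$ in $\HH_j(\kk_j)$. That image is Zariski dense, hence non-amenable by the Tits alternative. By Kesten's theorem the return probability decays exponentially in $\ell$, which gives (2). Thus $\gamma(S_i)>0$.

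Put $P_i=S_i[K]$ with $K$ large. Applying Corollary~\ref{join} to each factor in turn gives
\[
\gamma(G)\ge64^{-m}\min\Big\{\gamma(S_1),\dots,\gamma(S_m),\ \gamma\Big(\prod_iS_i/[P_i,P_i]\Big)\Big\}.
\]
By \eqref{comm}, the last group is a quotient of some $G/G[K']$. Hence $\gamma(G)>0$.

\emph{Step 3: The unipotent radical.} If it is nontrivial, its centre $\mathbb V$ is a nontrivial vector group, normal in $\G$. Put $V_p=G_p\cap\mathbb V(\Q_p)$. This is a lattice, and it is the standard one for almost all $p$. The action of $\G$ on $\mathbb V$ is defined over $\Q$, so for some $K$ each $G_p(K)$ acts trivially on $V_p/p^2V_p$. The induction hypothesis for the image of $\Gamma$ in $\G/\mathbb V$ gives $\gamma(G/V)>0$. By Proposition~\ref{extension}, $\gamma(G)>0$.

\emph{Step 4: The Archimedean place.} If $\infty\in V_\Gamma$, then $\G(\R)$ is a product of connected compact simple Lie groups, and $\Gamma$ is dense in it. There is a spectral gap on each factor, by Theorem~\ref{real}. A connected group and a profinite group have no common nontrivial quotient, so $\Gamma$ is dense in $\G(\R)\times G$. Theorem~\ref{dense} now lets us attach the simple factors to $G$ one at a time.
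\end{proof}

\appendix
\section{Groups with large abelianization}

The following extends the example of $\Z_p$ and $\R/\Z$ given in \cite[Appendix C]{GMM}.

\begin{proposition}\label{abelian}
If the abelianizations of the compact groups $G_1$ and $G_2$ both have infinite exponent, then some symmetric coupling of their Haar measures has no spectral gap.
\end{proposition}
\begin{proof}
Choose nontrivial characters $\chi_n$ of $G_1$ such that, for each $j\ne0$, the sequence $\chi_n^j$ leaves every finite set. One can take the powers of a character of infinite order, or else characters whose orders tend to infinity. By Bessel's inequality and Weyl's criterion, $\chi_n$ is asymptotically uniform on the circle when restricted to any set of positive measure. Choose $\psi_n$ for $G_2$ in the same way.

The couplings of the Haar measures form a compact metrizable space. Let $\mathcal U_j$ be the open set of those $\mu$ with ${\rm Re}\int\chi_n\otimes\bar\psi_n\,d\mu>1-1/j$ for some $n$. It is dense. Indeed, given $\mu$, take finite partitions of $G_1$ and $G_2$ into Borel sets of small diameter. On each product cell $E\times F$ of positive mass, replace $\mu$ by $\mu(E\times F)$ times a coupling of the normalized Haar measures on $E$ and $F$. The result is a coupling of the Haar measures close to $\mu$. For large $n$ we can choose the couplings on the cells so that $\chi_n(x)-\psi_n(y)$ is small in mean, since both terms are nearly uniform.

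By Baire's theorem, some coupling lies in every $\mathcal U_j$. Its symmetrization has $\lambda=1$.
\end{proof}

\end{document}
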